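\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\Ga}{\Gamma}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Curved analogues of invariant operators]{Curved analogues of
invariant differential operators;\\ conformal and CR structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An invariant differential operator on the homogeneous model of a
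geometric structure need not extend to curved geometries. For all
linear operators between irreducible bundles, we decide whether such an
extension exists for conformal structures, for CR structures, and for
partially integrable almost CR structures.

On CR manifolds every operator extends. In particular, there are CR
invariant powers of the sub--Laplacian for all weights allowed by the
sphere. For conformal structures of even dimension at least four and
almost CR structures of dimension at least five, the operators which do
not extend are exactly those joining the two ends of the
Bernstein--Gelfand--Gelfand (BGG) sequence of a non--trivial
representation. The obstruction we use also applies to all parabolic
contact structures other than contact projective ones.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

In \cite{PCS3}, \v Cap and Sala\v c prove that any invariant operator
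between irreducible bundles on parabolic contact structures descends to
quotients by transversal symmetries. For example, CR invariant
operators induce natural operators on K\"ahler manifolds. They apply
this to BGG operators and their relative versions, which are known to
exist on curved geometries. The homogeneous model carries further
invariant operators, such as powers of the sub--Laplacian. Which of the
operators on the model have \emph{curved analogues} is one of the basic
questions about parabolic geometries. Here we answer it for the two
most studied examples, conformal and CR structures.

For conformal structures of dimension $m$, Graham, Jenne, Mason and
Sparling \cite{GJMS} constructed invariant powers $\Delta^k$ of the
Laplacian, with the restriction $2k\leq m$ if $m$ is even. Extending
the curved translation principle of \cite{ER}, Eastwood and Slov\'ak
\cite{ES} found curved analogues of all operators outside of one
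family. This family consists of the \emph{long operators} in even
dimensions, which map the first bundle of a BGG sequence to the last
one. There is one of them for each irreducible representation $\bV$ of
the conformal algebra, and the trivial representation gives
$\Delta^{m/2}$. Graham \cite{Graham} proved that $\Delta^3$ has no
curved analogue for $m=4$, and Gover and Hirachi \cite{GH} proved this
for all $\Delta^k$ with $2k>m$ and $m\geq4$ even. It has been expected
that no long operator on tensors or spinors extends either, but to our
knowledge this has remained open.

On the CR sphere of dimension $2n+1$, there is an invariant $k$th power
$P_{w,w'}$ of the sub--Laplacian on densities of weight $(w,w')$
whenever $k=n+1+w+w'$ is a positive integer. Gover and Graham \cite{GG}
constructed curved analogues if $w$ and $w'$ are not both non--negative
integers, and also for $w=w'=0$. They showed in addition that all
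invariant operators extend in dimension three. An operator for $w=w'=1$
appears in the work \cite{HMM} of Hirachi, Marugame and Matsumoto. The
missing operators are again long operators, so the conformal case
suggests that most of them should not exist.

\smallskip

We prove that the expectation is correct for conformal structures, and
that CR structures behave in the opposite way. \emph{A conformally
invariant operator fails to have a curved analogue if and only if it is
the long operator of a non--trivial representation} (Theorem
\ref{thm:conf}). \emph{Every CR invariant operator has a curved
analogue, in all dimensions and signatures} (Theorem \ref{thm:CR}). The
difference comes from integrability: for partially integrable almost CR
structures of dimension at least five, the answer is the same as in the
conformal case (Theorem \ref{thm:almost}).

Section \ref{2} contains the obstruction. We linearize a hypothetical
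curved analogue at the model and apply the result to solutions of the
first BGG operator. This shows that the given operator has to factor
through the first BGG operator, see Theorem \ref{thm:obs}. No curvature
computations are needed, so we also get a short new proof of the
theorem of Gover and Hirachi.

In Section \ref{3}, we list the invariant operators on the CR sphere.
This rests on the known structure of the principal series of
$SU(n+1,1)$, see \cite{Kraljevic} and compare with \cite{BC}. We
include proofs because we need all infinitesimal characters. The curved
analogues are constructed in Section \ref{4}. The new step is
Proposition \ref{prop:amb}, by which $P_{0,0}$ can be coupled to tractor
bundles on integrable structures. It combines Fefferman's ambient space
\cite{Fef} and the method of harmonic extension from \cite{GJMS} with a
formal Hermitian--Einstein equation. We then apply curved translation
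as in \cite{ER,ES}, using the curved Casimir operators of \cite{Cas}.

\section{An obstruction to curved analogues}\label{2}

After fixing the setting, we derive an identity for the first variation
of a natural operator. Combined with the BGG machinery on the model,
this gives a necessary condition for the existence of a curved
analogue.

\subsection{Invariant operators and curved analogues}\label{2.1}
Let $(G,P)$ describe either conformal structures in dimension at least
three or parabolic contact structures of a type different from $C_n$,
see Chapter 4 of \cite{book}. Let $G_0\subset P$ be the Levi factor. Up
to a covering, a structure of this type is a reduction to $G_0$ of the
frame bundle of the tangent bundle, respectively of the conformally
symplectic frame bundle of a contact distribution. Every such reduction
is allowed. Our questions are local, so we take $G_0$ to be connected
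and regard orientations, spin structures and roots of line bundles as
part of the structure. A representation $\mathbb E$ of $P$ gives a
natural bundle $\cE$, which we call \emph{irreducible} if $\mathbb E$
is an irreducible complex representation. We complexify Lie algebras
without changing notation.

By an \emph{invariant operator} we mean a linear differential operator
$\Phi:\Ga(\cE)\to\Ga(\cF)$ on the model $G/P$ which commutes with the
action of $\fg$. These are dual to homomorphisms $M(\mathbb F)\to
M(\mathbb E)$, where $M(\mathbb E)=U(\fg)\otimes_{U(\fp)}\mathbb E^*$.
For irreducible bundles, the weighted order of $\Phi$ is determined by
the action of the grading element on $\mathbb E$ and $\mathbb F$. In
particular, an invariant operator from an irreducible bundle to itself
is a multiple of the identity.

\begin{definition}\label{def}
A \emph{natural operator} on a class of structures assigns to each
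structure a linear differential operator $\Ga(\cE)\to\Ga(\cF)$,
compatibly with local isomorphisms. With respect to local coordinates
and an adapted frame, its coefficients are required to be smooth
functions of a finite jet of that frame. It is a \emph{curved analogue}
of $\Phi$ if it equals $\Phi$ on the model.
\end{definition}

This includes all operators given by a universal formula in a
Levi--Civita or Tanaka--Webster connection and its curvature and
torsion, which do not depend on the choice of scale.

\subsection{BGG sequences on the model}\label{2.2}
Let $\bV$ be a finite dimensional irreducible representation of $\fg$.
On the model, its tractor bundle is trivialized by parallel sections,
so the twisted de--Rham complex is $(\Omega^*\otimes\bV,d)$, compare
with Section 4.5 of \cite{PCS3}. Let $\cH^\bV_k$ be the bundle induced
by $H_k(\fp_+,\bV)$ and let $D_k:\Ga(\cH^\bV_k)\to\Ga(\cH^\bV_{k+1})$
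be the BGG operators. By \cite{CSS,CD}, there are invariant operators
$$
S_k:\Ga(\cH^\bV_k)\to\Omega^k\otimes\bV,\qquad
\Pi_k:\Omega^k\otimes\bV\to\Ga(\cH^\bV_k)
$$
such that
\begin{equation}\label{chain}
dS_k=S_{k+1}D_k,\qquad \Pi_{k+1}d=D_k\Pi_k .
\end{equation}
The map $\Pi_0$ is induced by the projection onto the irreducible
quotient $\bV/\fp_+\bV$, and $S_0\Pi_0v=v$ for constant $v\in\bV$. A
\emph{long operator} of $\bV$ is a non--zero invariant operator from
$\cH^\bV_0$ to the last bundle of the sequence.

For $\bV=\fg$, the sequence is the deformation complex, see
\cite{deformations}. Sections of $\cH^\fg_0$ correspond to vector
fields in the conformal case and to contact vector fields in the
contact case, and $\Pi_0X$ is the field generated by $X\in\fg$. The
bundle $\cH^\fg_1$ is induced by the invariant complement $\mathfrak m$
to $\fg_0$ in $\mathfrak{gl}(\fg_{-1})$, respectively in
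$\mathfrak{csp}(\fg_{-1})$. The section $D_0\xi$ is the infinitesimal
change of the structure under the flow of $\xi$. In the conformal case,
$D_0$ is just the conformal Killing operator.

\subsection{The first variation}\label{2.3}
Invariance of bilinear differential operators is defined in the same
way as for linear ones.

\begin{lemma}\label{lem:var}
For each irreducible bundle $\cE$, there is an invariant bilinear
operator $\Ga(\cH^\fg_0)\times\Ga(\cE)\to\Ga(\cE)$, written as
$(\xi,\sigma)\mapsto L_\xi\sigma$, such that
$L_{\Pi_0X}\sigma=-X\cdot\sigma$ for $X\in\fg$ and such that the
following holds. If an invariant operator $\Phi:\Ga(\cE)\to\Ga(\cF)$
between irreducible bundles has a curved analogue, then there is an
invariant bilinear operator
$\Phi':\Ga(\cH^\fg_1)\times\Ga(\cE)\to\Ga(\cF)$ with
\begin{equation}\label{var}
\Phi'(D_0\xi,\sigma)=L_\xi\Phi\sigma-\Phi L_\xi\sigma .
\end{equation}
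\end{lemma}
\begin{proof}
We work with real $\xi$ and $h$ and extend complex linearly at the end.
In a local adapted frame $e$ on the model, a section $h$ of $\cH^\fg_1$
is an $\mathfrak m$--valued function, and the frame $e\exp(h)$ defines
a new structure. If we replace $e$ by $eg$ for a $G_0$--valued function
$g$, then $e\exp(h)$ is replaced by $e\exp(h)g$. So the new structure
depends only on $h$, and its irreducible bundles are canonically
identified with those of the model. The curved analogue thus gives
operators $\Phi_h$ between fixed bundles, and we put
$\Phi'(h,\sigma)=\frac{d}{dt}|_{t=0}\Phi_{th}\sigma$. By Definition
\ref{def}, this is a bilinear differential operator, and any curve
$h_t=th+O(t^2)$ leads to the same derivative. The construction commutes
with local automorphisms of the model, so $\Phi'$ is invariant.

Let $\phi_t$ be the flow of $\xi$. Locally and for small $t$, there is
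a unique decomposition $\phi_t^*e=e\exp(h_t)g_t$, where $h_t$ is small
and $\mathfrak m$--valued and $g_t$ is close to the unit of $G_0$. We
have $h_t=tD_0\xi+O(t^2)$. Pulling back sections and then using the
identification of bundles, we get operators $U_t$, which in the frame
$e$ are given by $U_t\sigma=g_t\cdot(\sigma\circ\phi_t)$. Put
$L_\xi=\frac{d}{dt}|_{t=0}U_t$. This again commutes with local
automorphisms. If $\xi$ is generated by $X\in\fg$, then $h_t=0$ and
$U_t$ is the action of $\exp(-tX)$. Finally, naturality says that
$\Phi_{h_t}U_t=U_t\Phi$, and differentiating gives \eqref{var}.
\end{proof}

\begin{thm}\label{thm:obs}
Let $\bV$ be a non--trivial irreducible representation of $\fg$, let
$\cF$ be an irreducible bundle, and let
$\Phi:\Ga(\cH^\bV_0)\to\Ga(\cF)$ be an invariant operator of positive
order. If $\Phi$ has a curved analogue on all structures of type
$(G,P)$, then $\Phi=QD_0$ for an invariant operator
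$Q:\Ga(\cH^\bV_1)\to\Ga(\cF)$.
\end{thm}
\begin{proof}
The map $v\mapsto\Phi\Pi_0v$ is $\fg$--equivariant, so it is determined
by its value at the base point, which is a $\fp$--homomorphism
$\bV\to\mathbb F$. Since $\Phi$ has positive order, $\mathbb F$ is not
isomorphic to $\bV/\fp_+\bV$. Hence $\Phi\Pi_0v=0$ for all $v\in\bV$.
Define invariant operators
\begin{align*}
A&:\bV\otimes\Ga(\cH^\fg_0)\to\Ga(\cH^\bV_0),&
A(v\otimes\xi)&=L_\xi\Pi_0v,\\
B&:\bV\otimes\Ga(\cH^\fg_1)\to\Ga(\cF),&
B(v\otimes h)&=\Phi'(h,\Pi_0v).
\end{align*}
Then \eqref{var} shows that $B\circ(\id\otimes D_0)=-\Phi A$.

Take bases $X_i$ and $X^i$ of $\fg$ which are dual for the Killing
form. The map $\iota:\bV\to\bV\otimes\fg$, $\iota(v)=\sum X_iv\otimes
X^i$, is equivariant, and applying it to the values of forms commutes
with $d$. Put
$$
T_k=(\id_\bV\otimes\Pi_k)\circ\iota\circ S_k:
\Ga(\cH^\bV_k)\to\bV\otimes\Ga(\cH^\fg_k),
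$$
where $S_k$ belongs to $\bV$ and $\Pi_k$ belongs to $\fg$. These
operators are invariant, and $(\id\otimes D_0)T_0=T_1D_0$ by
\eqref{chain}.

The invariant operator $AT_0$ maps the irreducible bundle $\cH^\bV_0$
to itself, so it is a multiple of the identity. For $v\in\bV$ we get
$$
AT_0\Pi_0v=\textstyle\sum_iL_{\Pi_0X^i}\Pi_0X_iv
=-\Pi_0\sum_iX^iX_iv=-\gamma\,\Pi_0v,
$$
where $\gamma$ is the Casimir eigenvalue of $\bV$. Thus
$AT_0=-\gamma\id$ and
$$
\gamma\Phi=-\Phi AT_0=B(\id\otimes D_0)T_0=BT_1D_0 .
$$
Since $\bV$ is non--trivial, $\gamma\neq0$.
\end{proof}

\subsection{Conformal structures}\label{2.4}
We can now complete the classification in the conformal case.

\begin{thm}\label{thm:conf}
Consider conformal structures of any signature in dimension $m\geq3$.
An invariant operator between irreducible bundles has no curved
analogue if and only if $m$ is even and it is a long operator of a
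non--trivial representation.
\end{thm}
\begin{proof}
By \cite{ES}, all invariant operators between irreducible bundles have
curved analogues, except possibly the long operators for even $m$. The
long operator of the trivial representation is $\Delta^{m/2}$, which
has a curved analogue by \cite{GJMS}.

For even $m$, a non--zero invariant operator of positive order between
bundles of a BGG sequence maps $\cH^\bV_k$ either to $\cH^\bV_{k+1}$ or
to $\cH^\bV_{m-k}$, see \cite{BC,ES}. Since $m\geq4$, there is none
from $\cH^\bV_1$ to $\cH^\bV_m$. So a long operator does not factor
through $D_0$, and Theorem \ref{thm:obs} applies.
\end{proof}

\section{Invariant operators on the CR sphere}\label{3}

From now on $G=SU(p+1,q+1)$ with $p+q=n\geq1$. The structures of type
$(G,P)$ are the partially integrable almost CR structures of dimension
$2n+1$ and signature $(p,q)$. The complexified contact distribution
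splits as $H^{1,0}\oplus H^{0,1}$, and we speak of a \emph{CR
structure} if the two summands are involutive. In this section we only
consider the model.

\subsection{Labels and elementary operators}\label{3.1}
We label an irreducible representation by the highest weight of its
dual plus half the sum of the positive roots. The irreducible bundles
$\cE_x$ then have labels
$$
x=(a|c|b)=(a|c_1,\dots,c_n|b),
$$
taken modulo a common shift of all entries. We normalize them so that
$c_1>\dots>c_n$ are integers, and then $a+b\in\bZ$. We write $M(x)$ for
the corresponding generalized Verma module. If there is a non--zero
invariant operator from $\cE_x$ to $\cE_y$, with $y=(a'|c'|b')$, we may
assume that $y$ is a permutation of $x$ and that $y-x$ is integral. The
weighted order of the operator is $(a-b)-(a'-b')$.

The density bundle $\cE(w,w')$, with $w-w'\in\bZ$, has the label
$(w+n+1|n,\dots,1|-w')$. The bundles $\cH^\bV_0$ are those whose label
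is integral and strictly decreasing.

Suppose that $a$ is an integer with $a>c_n$ which is not an entry of
$c$. The \emph{left move} exchanges $a$ with the largest entry of $c$
below $a$. Let $\fp_1\supset\fp$ be the complex parabolic subalgebra
whose Levi factor $\mathfrak{gl}(n+1,\bC)$ corresponds to the first
$n+1$ entries. If $y$ arises from $x$ by the left move, the BGG
resolution for projective $n$--space provides a non--zero homomorphism
\begin{equation}\label{rel}
U(\fp_1)\otimes_{U(\fp)}\mathbb E_y^*\to
U(\fp_1)\otimes_{U(\fp)}\mathbb E_x^* .
\end{equation}
Inducing to $\fg$, we get a non--zero invariant operator from $\cE_x$
to $\cE_y$. Symmetrically, the \emph{right move} exchanges $b$ with the
smallest entry of $c$ above $b$, and it also gives an invariant
operator. We call these the left and right \emph{elementary operators}.
They are the relative BGG operators of \cite{Rel}.

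An \emph{exchange operator} is a non--zero invariant operator from
$\cE_{(a|c|b)}$ to $\cE_{(b|c|a)}$, where $a-b$ is a positive integer.
The operators $P_{w,w'}:\Ga(\cE(w,w'))\to\Ga(\cE(w-k,w'-k))$ are
examples, with $k=a-b$. The long operators are the exchange operators
defined on the bundles $\cH^\bV_0$.

\subsection{The structure of the principal series}\label{3.2}
Homomorphisms between the modules $M(x)$ do not depend on the real
form. To classify them, we may therefore take $G=SU(n+1,1)$. Let
$K=S(U(n+1)\times U(1))$ and decompose $\fg=\mathfrak
s^-\oplus\mathfrak k\oplus\mathfrak s^+$ under $K$. By Frobenius
reciprocity and the branching rule for $U(n)\subset U(n+1)$, the
$K$--types in $\Ga(\cE_x)$ have multiplicity one and are indexed by the
box
$$
B(x)=\{\mu\in(\bZ+\tfrac12)^{n+1}:
\mu_0>c_1>\mu_1>\dots>c_n>\mu_n\}.
$$
Here $\mu$ is the label for $U(n+1)$, and the remaining character is
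determined by $\mu$ and the sum of the entries of $x$. The space
$\mathfrak s^\pm$ maps the type $\mu$ into the sum of the types $\mu\pm
e_s$. Each of these \emph{transitions} is a multiple of a fixed
$K$--homomorphism. We call $\ell=\mu_s+\frac12$ the \emph{level}
between $\mu$ and $\mu+e_s$.

\begin{lemma}\label{lem:K}
Let $\mu,\mu+e_s\in B(x)$ be separated by the level $\ell$. The upward
transition between them vanishes if and only if $\ell=a$, and the
downward transition vanishes if and only if $\ell=b$.
\end{lemma}
\begin{proof}
Fix $c$. Changing $a$ and $b$ amounts to tensoring with a bundle
$\cE(w,w')$. This multiplies the action of $G$ by $J^w\bar J^{w'}$,
where $J$ is the usual holomorphic factor of automorphy of the ball.
Hence the action of one of the spaces $\mathfrak s^\pm$ is affine in
$a$ and independent of $b$, while the action of the other one is affine
in $b$ and independent of $a$.

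For integers $a>c_1$ and $b<c_n$, the space $\Ga(\cE_x)$ contains the
finite dimensional representation with label $x$, which consists of the
types with $a>\mu_0$ and $\mu_n>b$. For large $a$ and $-b$, the
Gelfand--Tsetlin formulae (see \cite{Molev}) show that the product of
the two transitions is $C(\ell-a)(\ell-b)\prod_i(\ell-c_i)$, where
$C\neq0$ does not depend on $a$ and $b$. Since $\ell$ is not an entry
of $c$, one transition is a non--zero multiple of $\ell-a$ and the
other one is a non--zero multiple of $\ell-b$. The finite dimensional
subspace is invariant, so $\mu_0$ cannot be raised across $a$. Thus it
is $\mathfrak s^+$ whose action depends on $a$.
\end{proof}

\subsection{The list of operators}\label{3.3}
The classification now reduces to a comparison of two boxes.

\begin{prop}\label{prop:list}
Let $\Phi:\Ga(\cE_x)\to\Ga(\cE_y)$ be a non--zero invariant operator,
where $x=(a|c|b)$ and $y=(a'|c'|b')$ are different.

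(1) If $c\neq c'$, then $\Phi$ is a multiple of an elementary operator
or of a composition, in some order, of one left and one right
elementary operator.

(2) If $c=c'$, then $\Phi$ is an exchange operator. If some entry of
$c$ lies strictly between $b$ and $a$, then $\Phi$ is unique up to
scale.
\end{prop}
\begin{proof}
Let $\Sigma\subset B(x)\cap B(y)$ be the non--empty set of types on
which $\Phi$ does not vanish. Consider two adjacent types in $B(x)\cap
B(y)$ which are separated by a level different from $a$ and $a'$. Since
$\Phi$ commutes with the upward transition, either both of them lie in
$\Sigma$ or none does. We will use the following consequence. Suppose
that $B_0\subset B(x)\cap B(y)$ is a box which contains $\Sigma$ for
every $\Phi$, and inside of which the levels $a$ and $a'$ do not occur.
Then $\Sigma=B_0$ for every $\Phi\neq0$, so $\Phi$ is unique up to
scale.

(1) Take $\mu\in\Sigma$ and suppose that $c'_s>c_s$. Inside of $B(y)$
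we can raise $\mu_s$ to $c_s+\frac12$. The resulting type is not in
$B(x)$ and hence not in the image of $\Phi$. Since the image is a
submodule, we must have crossed the level $a'$. Next, replace
$\mu_{s-1}$ in $\mu$ by $c'_s-\frac12$. This gives a type in
$B(x)\setminus B(y)$, which lies in the kernel of $\Phi$. Raising it
back to $\mu$, we must cross the level $a$. Thus
\begin{equation}\label{up}
\mu_s<a'\leq c_s<c'_s\leq a<\mu_{s-1}.
\end{equation}
If $c'_t<c_t$, the same argument with downward transitions gives
\begin{equation}\label{down}
\mu_t<b\leq c'_t<c_t\leq b'<\mu_{t-1}.
\end{equation}
In particular, there is at most one such index $s$ and at most one such
index $t$. By the symmetry between left and right, we may assume that
$s$ exists. The box $B_0\subset B(x)\cap B(y)$ defined by $\mu_s<a'$
and $\mu_{s-1}>a$ has the properties required above, so $\Phi$ is
unique up to scale. For an elementary operator, this also shows that
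$\Sigma=B(x)\cap B(y)$.

Now we use that $y$ is a permutation of $x$. If $t$ exists as well, we
compare the entries in the intervals $(\mu_s,\mu_{s-1})$ and
$(\mu_t,\mu_{t-1})$. This shows that $y$ arises by exchanging $a$ with
$c_s$ and $b$ with $c_t$, which is a left move followed by a right
move. If $t$ does not exist, then $(a',c'_s,b')$ is a permutation of
$(a,c_s,b)$. Displaying only these entries, \eqref{up} leaves three
possibilities, each of which is reached by moves:
\begin{gather*}
(a|c_s|b)\to(c_s|a|b),\\
(a|c_s|b)\to(a|b|c_s)\to(b|a|c_s)\quad\text{with }\mu_s<b<c_s,\\
(a|c_s|b)\to(c_s|a|b)\to(c_s|b|a)\quad\text{with }c_s<b<a.
\end{gather*}
Whenever two moves occur, $\mu$ also lies in the box of the
intermediate label. So the composition of the elementary operators does
not vanish on $\mu$, and by uniqueness $\Phi$ is a multiple of it.

(2) Here $y=(b|c|a)$, and $a-b$ is a positive integer since $\Phi$ has
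positive order. Across the level $a$, the upward transition vanishes
for $x$ but not for $y$, so $\Phi$ vanishes on the types just below
this level. Likewise, $\Phi$ vanishes on the types just above the level
$b$. If an entry of $c$ separates $a$ and $b$, these two levels cannot
occur in the same coordinate of $B(x)$. Then $\Phi$ vanishes on all
types below the level $a$ and on all types above the level $b$, as far
as these levels occur. The remaining types form a box $B_0$ as above.
\end{proof}

\section{Curved analogues on CR manifolds}\label{4}

For a representation $\bW$ of $G$ with tractor bundle $\mathcal W$, we
have $\Ga(\mathcal W\otimes\cE)=\bW\otimes\Ga(\cE)$ on the model. We
say that an invariant operator $\Phi$ \emph{can be coupled} on a class
of structures if $\id_\bW\otimes\Phi$ has a curved analogue on this
class for every $\bW$. We first show that some basic operators can be
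coupled, and then obtain all exchange operators from them.

\subsection{Operators which do not need integrability}\label{4.1}
The following lemma collects known constructions.

\begin{lemma}\label{lem:strong}
The following operators can be coupled on all partially integrable
almost CR structures: operators of weighted order at most two defined
on an irreducible bundle, elementary operators, and the operators
$P_{w,w'}$ with $k\leq n$.
\end{lemma}
\begin{proof}
Let $\omega$ be the canonical Cartan connection. Let $X\in\fg$ act on
$\bW$--valued functions on the Cartan bundle by
$f\mapsto\omega^{-1}(X)f+X\cdot f$. These operators satisfy the
commutation relations of $\fg$ whenever one of the two elements lies in
$\fp$. Imposing only those relations in the definition of $M(\mathbb
E)$ gives the semiholonomic Verma module $\overline M(\mathbb E)$ of
\cite{ES}. So $\Phi$ can be coupled if the $\fp$--homomorphism $\mathbb
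F^*\to M(\mathbb E)$ which defines it lifts to $\overline M(\mathbb
E)$.

For irreducible $\mathbb E$, the surjection $\overline M(\mathbb E)\to
M(\mathbb E)$ is bijective in weighted degrees zero and one, and
$\fp_+$ lowers the degree. Hence in weighted order at most two, any
$G_0$--equivariant lift is a $\fp$--homomorphism.

BGG operators are induced by homomorphisms on semiholonomic jets, see
\cite{CSS}. Since the nilradical of $\fp_1$ is an ideal contained in
$\fp$, it acts trivially on the semiholonomic versions of the modules
in \eqref{rel}. So the result for projective $n$--space provides a lift
of \eqref{rel}, and hence of each elementary operator.

If $k\leq n$, then $w+w'<0$. In this case, it is shown in \cite{GG}
that $P_{w,w'}$ is a multiple of a composition of tractor
$D$--operators and the invariant sub--Laplacian, each twisted by a
tractor bundle, and of contractions. The untwisted operators are
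defined on densities and have weighted order two, so the first part
applies.
\end{proof}

\subsection{Coupling the critical operator}\label{4.2}
This is the only step in which we use integrability. The construction
also covers the case $k\leq n$ again.

\begin{prop}\label{prop:amb}
Suppose that $k=n+1+w+w'$ is a positive integer and that $k\leq n$ or
$w=w'=0$. Then $P_{w,w'}$ can be coupled on CR structures.
\end{prop}
\begin{proof}
We work with Taylor series at a point. By the formal Frobenius theorem,
there are formal CR functions $z=(z^1,\dots,z^{n+1})$ which identify
the manifold with a formal real hypersurface in $\bC^{n+1}$. By
\cite{Fef}, there is a defining function $\rho$ which solves the
complex Monge--Amp\`ere equation up to $O(\rho^{n+2})$, and once its
sign is fixed, it is unique modulo $\rho^{n+3}$. Put $r=|z^0|^2\rho$ on
$\bC^*\times\bC^{n+1}$. A change of coordinates $F$ is lifted by
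multiplying $z^0$ with $(\det F')^{-1/(n+2)}$, and then $r$ is
independent of all choices modulo $r^{n+3}$. Sections of $\cE(w,w')$
are the functions on $\{r=0\}$ which are homogeneous of bidegree
$(w,w')$ in $z^0$.

The matrix $\partial_A\partial_{\bar B}r$ is invertible, and its inverse
$r^{A\bar B}$ is well defined modulo $r^{n+1}$. With $Z=z^0\partial_0$,
homogeneity of $r$ gives
\begin{equation}\label{euler}
r^{A\bar B}\partial_{\bar B}r=Z^A,\qquad
r^{A\bar B}\partial_Ar=\bar Z^{\bar B},\qquad Zr=\bar Zr=r .
\end{equation}

On a CR manifold, the Cartan curvature vanishes on $\Lambda^2H^{1,0}$
and on $\Lambda^2H^{0,1}$, see \cite{CM}. Hence a tractor bundle
$\mathcal W$ has a formal frame $u$ which is parallel along $H^{0,1}$
and a formal frame $u'$ which is parallel along $H^{1,0}$. Write
$u=u'h$, and describe sections of $\mathcal W\otimes\cE(w,w')$ by their
components $f$ in the frame $u$. Extend the matrix $h$ off the
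hypersurface, independently of $z^0$, and put
$$
\theta=h^{-1}\partial h,\qquad
\kappa=r^{A\bar B}\partial_{\bar B}\theta_A,\qquad
\Box f=r^{A\bar B}(\partial_A+\theta_A)\partial_{\bar B}f .
$$
A change of the two frames replaces $h$ by $g'(\bar z)hg(z)$ and $f$ by
$g^{-1}f$, for invertible matrices of power series $g$ and $g'$. This
conjugates both $\kappa$ and $\Box$ by $g$.

Next, we normalize the extension of $h$. Replace $h$ by $h(1+r^lU)$,
where $l\geq1$ and $U$ has bidegree $(-l,-l)$. Then $\theta$ changes by
\begin{equation}\label{theta}
lr^{l-1}U\partial r+r^l\eta
\end{equation}
for a matrix $\eta$ of $(1,0)$--forms. Since $\theta(Z)=0$ for both
extensions, $\eta(Z)=-lU$. By \eqref{euler}, the change of $\kappa$
modulo $r^l$ is
$$
l\big((l-1)-l+(n+2)\big)r^{l-1}U+lr^{l-1}\eta(Z)
=l(n+1-l)r^{l-1}U .
$$
Using this for $l=1,\dots,n$, we see that there is an extension with
$\kappa=O(r^n)$, and that it is unique modulo $r^{n+1}$. The condition
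$\kappa=O(r^n)$ is not affected by the ambiguity in $r^{A\bar B}$.

The remaining freedom in $h$ is the case $l=n+1$ of \eqref{theta}. For
$f$ of bidegree $(w,w')$, it changes $\Box f$ by
\begin{equation}\label{key}
(n+1)r^nU\,\bar Zf+O(r^{n+1})=(n+1)w'r^nUf+O(r^{n+1}).
\end{equation}
The ambiguity in $r^{A\bar B}$ changes $\Box f$ by $O(r^{n+1})$. Under
either of our assumptions, $\Box f$ is therefore well defined modulo
$r^k$.

If $r^l\varphi$ has bidegree $(w,w')$, then \eqref{euler} and
$\theta(Z)=0$ imply
$$
\Box(r^l\varphi)=l(k-l)r^{l-1}\varphi+r^l\Box\varphi .
$$
So each section has a homogeneous extension $f$ with $\Box
f=O(r^{k-1})$. This extension is unique modulo $r^k$, and the
restriction of $r^{1-k}\Box f$ to $\{r=0\}$ does not depend on it. By
the above, this restriction defines a section of $\mathcal
W\otimes\cE(w-k,w'-k)$ which is independent of all choices. Its value
at the given point is obtained by algebraic operations from finitely
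many Taylor coefficients of the structure and of the section. Hence we
have constructed a natural operator.

On the model we can take $u=u'$ to be parallel and $h=1$. Then $\Box$
is the flat ambient Laplacian acting on each component. The obstruction
to harmonic extension for this Laplacian is a non--zero multiple of
$P_{w,w'}$, see \cite{GJMS,GG}.
\end{proof}

\subsection{Translation}\label{4.3}
We recall the properties of the curved Casimir operator $\mathcal C$
from \cite{Cas}. This is a natural operator on the sections of any
natural bundle, which commutes with the bundle maps induced by
$P$--homomorphisms. On the model, it is the action of the Casimir
element. On $\cE_z$, it acts by the same scalar as on the model. For
labels with a fixed sum of entries, we can normalize $\mathcal C$ so
that this scalar is the sum $|z|^2$ of the squares of the entries.

\begin{prop}\label{prop:trans}
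Each exchange operator $\Phi$ can be written as
$L'\circ(\id_\bW\otimes\Phi_0)\circ L$, where $L$ and $L'$ have curved
analogues on all partially integrable almost CR structures. Here
$\Phi_0$ is an exchange operator of weighted order two, or an operator
$P_{w,w'}$ with $k\leq n$, or $P_{0,0}$. The last case occurs only if
$\Phi$ is a long operator.
\end{prop}
\begin{proof}
Let $\Phi$ map $\cE_x$ to $\cE_y$, with $x=(a|c|b)$ and $y=(b|c|a)$.
Since $a\pm b\in\bZ$, the numbers $a$ and $b$ both lie in $\bZ$ or both
lie in $\bZ+\frac12$. Define $i$ and $j$ by
\begin{equation}\label{order}
c_1>\dots>c_i\geq a>c_{i+1}>\dots>c_{n-j}>b\geq c_{n-j+1}>\dots>c_n .
\end{equation}
We choose a label $x^0=(a^0|c^0|b^0)$ and put $y^0=(b^0|c^0|a^0)$.
\begin{itemize}
\item If $i+j=n$, we obtain $x^0$ by subtracting $a-b-1$ from the
entries $a,c_1,\dots,c_i$ of $x$. Then $a^0-b^0=1$, so operators from
$\cE_{x^0}$ to $\cE_{y^0}$ have weighted order two.
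\item If $i+j<n$, we put $c^0=(n,\dots,1)$. We take
$(a^0,b^0)=(n-i+1,j)$ if $a\in\bZ$, and
$(a^0,b^0)=(n-i+\frac12,j+\frac12)$ otherwise. Then $\cE_{x^0}$ is a
density bundle, and we let $\Phi_0$ be the operator $P_{w,w'}$ on it.
We have $1\leq k\leq n$ unless $a\in\bZ$ and $i=j=0$, in which case
$\Phi_0=P_{0,0}$ and $\Phi$ is long.
\end{itemize}

If we arrange the entries as in \eqref{order}, then both $x^0$ and the
integral weight $\nu=x-x^0$ are weakly decreasing. Let $\bW^*$ be the
irreducible representation with extremal weight $\nu$. The bundle
$\mathcal W\otimes\cE_{x^0}$ has a natural filtration by the
eigenvalues of the grading element. Its irreducible subquotients have
labels $z=x^0+\nu'$ for weights $\nu'$ of $\bW^*$, and $\cE_x$ occurs
once. The smaller the difference between the first and the last entry
of $z$, the deeper $\cE_z$ lies in the filtration.

We have $|\nu'|\leq|\nu|$ and $\langle x^0,\nu'\rangle\leq\langle
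x^0,\nu\rangle$. Hence $|z|\leq|x|$, and equality forces $z$ to arise
from $x$ by a permutation which fixes $x^0$. If $i+j=n$, such a
permutation also fixes $x$. If $i+j<n$, it can only exchange $a$ with
$c_i$, or $b$ with $c_{n-j+1}$, or both. In any case, a subquotient
$\cE_z$ with $z\neq x$ and $|z|=|x|$ lies strictly higher than $\cE_x$.
In the same way, $\cE_y$ occurs once in $\mathcal W\otimes\cE_{y^0}$,
and any other subquotient there with the same Casimir eigenvalue lies
strictly deeper.

We now proceed as in \cite{Cas}. Lift a section of $\cE_x$ to the
corresponding filtration component of $\mathcal W\otimes\cE_{x^0}$, and
apply the product of the operators $\mathcal C-|z|^2$ over all
subquotients strictly deeper than $\cE_x$. The result is independent of
the lift, so we get a natural operator $L$. Modulo the next filtration
component, $L$ is a non--zero multiple of the inclusion of $\cE_x$.
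Dually, on $\mathcal W\otimes\cE_{y^0}$ we apply the product of the
operators $\mathcal C-|z|^2$ over all subquotients strictly higher than
$\cE_y$. The result lies in the filtration component belonging to
$\cE_y$, and projecting it to $\cE_y$ gives a natural operator $L'$. On
that component, $L'$ is a non--zero multiple of the projection.

It remains to study the composition on the model. It is dual to
\begin{equation}\label{comp}
M(y)\to\bW^*\otimes M(y^0)\to\bW^*\otimes M(x^0)\to M(x),
\end{equation}
and the first map is injective. If $i+j=n$, the outer maps identify
$M(y)$ and $M(x)$ with the generalized eigenspaces of $\mathcal C$ for
the eigenvalue $|x|^2$. So \eqref{comp} is the image of $\Phi_0$ under
a translation functor. Since $x^0$ and $x$ lie in the same facet, this
functor is an equivalence, see Section 7.8 of \cite{Hum}. Hence $\Phi$
is obtained for a suitable $\Phi_0$.

Let $i+j<n$. Then $M(x^0)$ and $M(y^0)$ are free of rank one over the
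domain $U(\fg_-)$, so the second map in \eqref{comp} is injective, too.
Let $N\subset\bW^*\otimes M(x^0)$ be the submodule which corresponds to
the subquotients not deeper than $\cE_x$. It contains the image of
$M(y)$, because the eigenvalue $|x|^2$ does not occur on the quotient
by $N$. The kernel of $N\to M(x)$ is filtered by modules $M(z)$ with
$z\neq x$. If \eqref{comp} were zero, we would thus get a non--zero
invariant operator from $\cE_z$ to $\cE_y$ for some $z\neq x$ with
$|z|=|x|$.

The middle block of such a $z$ differs from $c$. By Proposition
\ref{prop:list}, $y$ would arise from $z$ by at most one left and one
right move. Suppose that $z$ has first entry $c_i>a$, so $a$ is the
$i$th entry of its middle block. Since $i<n-j$, a right move does not
affect this position. After the moves, the first entry is therefore
$c_i$ or $a$, whereas the first entry of $y$ is $b$. The case that $z$
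has last entry $c_{n-j+1}<b$ is symmetric. So \eqref{comp} is
non--zero. By part (2) of Proposition \ref{prop:list}, it is dual to a
non--zero multiple of $\Phi$, and we rescale $L$.
\end{proof}

\subsection{The classification of curved analogues}\label{4.4}
We now combine the preceding results, first for integrable structures.

\begin{thm}\label{thm:CR}
On CR structures of any signature and any dimension $2n+1\geq3$, every
invariant operator between irreducible bundles has a curved analogue.
In particular, whenever $w-w'\in\bZ$ and $k=n+1+w+w'$ is a positive
integer, there is a CR invariant $k$th power of the sub--Laplacian
$$
\Ga(\cE(w,w'))\to\Ga(\cE(w-k,w'-k)).
$$
\end{thm}
\begin{proof}
A composition of curved analogues is a curved analogue of the
composition. By Proposition \ref{prop:list}, it thus suffices to treat
elementary operators and exchange operators. The former are covered by
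Lemma \ref{lem:strong}. For the latter we use Proposition
\ref{prop:trans}, in which $\Phi_0$ can be coupled by Lemma
\ref{lem:strong} or Proposition \ref{prop:amb}.
\end{proof}

In dimension three, integrability is automatic. In higher dimensions,
it cannot be dropped.

\begin{thm}\label{thm:almost}
Consider partially integrable almost CR structures of any signature in
dimension $2n+1\geq5$. An invariant operator between irreducible
bundles has no curved analogue if and only if it is a long operator of
a non--trivial representation.
\end{thm}
\begin{proof}
For operators which are not long, the proof of Theorem \ref{thm:CR}
does not need Proposition \ref{prop:amb}, so it applies without
integrability. The long operator of the trivial representation is
$P_{0,0}$, for which Matsumoto \cite{Mat} constructed a curved analogue
on partially integrable structures.

Let $\bV$ be non--trivial, and let $(x_0|x_1,\dots,x_n|x_{n+1})$ be the
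strictly decreasing label of $\cH^\bV_0$. The target of a long operator
has the label $y=(x_{n+1}|x_1,\dots,x_n|x_0)$. The two summands of
$\cH^\bV_1$ have the labels
$$
(x_1|x_0,x_2,\dots,x_n|x_{n+1})\quad\text{and}\quad
(x_0|x_1,\dots,x_{n-1},x_{n+1}|x_n),
$$
whose middle blocks differ from that of $y$. Apply at most one left and
one right move to the first of them. The last entry either remains
$x_{n+1}$ or becomes the smallest of $n\geq2$ distinct entries, so it
is not $x_0$. Symmetrically, the first entry of the second label cannot
become $x_{n+1}$. By Proposition \ref{prop:list}, there is no non--zero
invariant operator from $\cH^\bV_1$ to $\cE_y$, and Theorem
\ref{thm:obs} completes the proof.
\end{proof}

\begin{remark}
(1) Theorems \ref{thm:obs} and \ref{thm:CR} are consistent. If an
operator is defined on CR structures only, then $\Phi'(h,\cdot)$ makes
sense only for $h$ which satisfy the linearized integrability
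condition. The operator $BT_1$ is then not defined on all sections of
$\cH^\bV_1$.

(2) The local contactifications of a pseudo--K\"ahler manifold are CR
manifolds. So for bundles associated to $PSU(p+1,q+1)$, the
construction in Section 2 of \cite{PCS3} applies to all operators from
Theorem \ref{thm:CR}. Every invariant operator between such bundles on
the model thus descends to a natural operator on pseudo--K\"ahler
manifolds, with no condition on the Bochner curvature.
\end{remark}

\end{document}
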